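# The special automorphism group of affine space is topologically simple

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an infinite field and $n\ge 2$. We prove that the group $\mathrm{SAut}_k(\mathbb A^n)$ of polynomial automorphisms of Jacobian one has no proper nontrivial closed normal subgroup. Shafarevich asserted this in characteristic zero, but his proof rests on a statement later shown to be false, and only the case $n=2$ was known. More generally, we determine which word maps with constants on this group have dense image. In particular, the product of any two nontrivial conjugacy classes is dense.

## 1. Introduction

Throughout, $k$ is an infinite field of any characteristic, $n\ge2$, and
$$G=\mathrm{SAut}_k(\mathbb A^n).$$
A subset of $G$ is closed in the *Zariski ind-topology* if, for every $d$, it meets the set of elements of degree at most $d$ in a Zariski closed subset of that set. If $k$ has a nontrivial absolute value, the *Euclidean ind-topology* is defined in the same way.

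### Previous results

Shafarevich ([Sh66], [Sh81, Theorem 5]) asserted that in characteristic zero $G$ has no proper nontrivial closed normal subgroup. His argument combined the simplicity of the Lie algebra with a Lie correspondence for ind-groups. Furter and Kraft [FK] disproved that correspondence. The following results were known.

- For $n=2$, Danilov [Da] showed that $G$ is not simple as an abstract group.
- Over an algebraically closed field of characteristic zero, Kraft [Kr] showed that every nontrivial homomorphism from $G$ to an ind-group is a closed immersion. This does not give simplicity, because a closed normal subgroup is not known in advance to be such a kernel.
- Lewis [Le] showed that a normal subgroup containing the translations contains all tame elements of $G$, that is, those generated by affine and triangular maps. By a computation of Maubach and Poloni [MP], it also contains some wild elements, such as Nagata's automorphism.
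- The best previous result is due to Blanc [Bl]: *every nontrivial closed normal subgroup of $G$ contains all tame elements of $G$.* This settles $n=2$, where every automorphism is tame. Blanc calls the general case "the main question in this context, still open in general".

For $n\ge3$ no explicit generating set of $G$ is known. Blanc and Zimmermann [BZ] proved topological simplicity of the Cremona groups without using generators, by conjugating with homotheties. Those conjugations are not available in $G$, since they change the volume form.

### New results

**Theorem A.** *For every infinite field $k$ and every $n\ge2$, the only closed normal subgroups of $\mathrm{SAut}_k(\mathbb A^n)$ are the trivial group and the whole group. This holds in the Zariski ind-topology, and in the Euclidean ind-topology when it is defined.*

The field must be infinite. Over a finite field the group is discrete, and the kernel of its action on $k^n$ is a proper nontrivial normal subgroup.

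Theorem A follows from a stronger statement. Let $\mathbb F$ be the free group on $X_1,\dots,X_\ell$. A *word with constants* is an element $w$ of the free product $G*\mathbb F$. It defines a map $G^\ell\to G$. Call $w$ *exceptional* if
$$w=c\,ufu^{-1}\qquad\text{with } c,f\in G,\ u\in G*\mathbb F .$$
Put $K=k[t,t^{-1}]$ and $\mathcal G=\mathrm{SAut}_K(\mathbb A^n)$.

**Theorem B.** *If $w$ is not exceptional, then for every $g\in G$ there are $h_1,\dots,h_\ell\in\mathcal G$ such that $w(h_1,\dots,h_\ell)$ has coefficients in $k[t]$ and equals $g$ at $t=0$. In either topology, a word map with constants has dense image if and only if the word is not exceptional.*

In particular, every nontrivial word without constants has dense image. This is the analogue for $G$ of Borel's theorem on semisimple groups [Bo]. Also, the product of any two nontrivial conjugacy classes is dense. To our knowledge, both consequences are new even for $n=2$.

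The main step says that every automorphism is asymptotically tame near a general point at infinity. An automorphism is *elementary* if it adds to one coordinate a polynomial in the others. Let $\mathcal E\subset\mathcal G$ be the group generated by the elementary automorphisms over $K$.

**Theorem C.** *Let $f\in\mathcal G$ and let $L\ge1$ be an integer. There is a nonzero $J\in k[x_1,\dots,x_n]$ such that, for every $a\in k^n$ with $J(a)\neq0$, there is $\sigma\in\mathcal E$ with*
$$\sigma\big(f(x+t^{-L}a)\big)\in x+t\,k[t,x]^n .$$

We do not decide whether $G$ is abstractly simple for $n\ge3$, or whether its tame subgroup is dense.

### Origin of the method

Autissier, Furter and Yasinsky [AFY] proved that every polynomial in one variable is a limit of $r$-th iterates. They send the orbit through points $\varepsilon^{-2r}a_i$ that escape to infinity. Near these points, interpolation prescribes the behaviour of a single polynomial independently. A polynomial with a simple zero at $a_i$ then removes the large part of a point and recovers the small part.

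We use both devices. In Section 3, the polynomial with a simple zero becomes an algebraic relation among leading terms. Repeating this step is a form of Néron's smoothening process [BLR, Chapter 3]. In Section 4, interpolation near escaping points is carried out by automorphisms, in the spirit of Andersén–Lempert theory [FR]. Section 5 prescribes an orbit letter by letter, as in [AFY] and in the study of highly transitive actions (compare [HO]).

## 2. Notation

Products of maps are compositions, and $\mathrm{Jac}$ denotes the Jacobian determinant with respect to the variables other than $t$. The symbol $O(t^M)$ denotes an expression in which only powers $t^j$ with $j\ge M$ occur. A bar denotes reduction modulo $t$. For $v\in K^n$, put $T_v(x)=x+v$.

The group $\mathcal E$ contains the translations and $\mathrm{SL}_n(k)$. By Whitehead's lemma it contains the diagonal matrices of determinant one over $K$. It is normalised by all invertible diagonal matrices over $K$. Hence:

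**(2.1)** A product of elements of $\mathcal E$ and invertible diagonal matrices over $K$ lies in $\mathcal E$ if its Jacobian is one.

Put $\mathcal G_0=\mathcal G\cap k[t,x]^n$. This is a group. Indeed, after composing with a translation over $k[t]$, an element of $\mathcal G_0$ fixes the origin and has linear part in $\mathrm{SL}_n(k[t])$. Its formal inverse then has coefficients in $k[t]$, and it equals the polynomial inverse. Reduction modulo $t$ is a homomorphism $\mathcal G_0\to G$. We denote its kernel by $\mathcal G_1$.

For $\eta\in\mathcal G_0$, the specialisation $\eta_\lambda$ at $t=\lambda$ has bounded degree and depends polynomially on $\lambda\in k$. So in either topology:

**(2.2)** If $Z\subset G$ is closed and $\eta_\lambda\in Z$ for all $\lambda\in k^*$, then $\eta_0\in Z$.

## 3. Proof of Theorem C

Fix $f$ and $L$. Choose $d$ so large that
$$\varphi(x)=t^d f(t^{-L}x)\in k[t,x]^n .$$
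Then $\varphi$ is an automorphism over $K$, and $\mathrm{Jac}\,\varphi=t^m$ with $m=n(d-L)\ge0$. We remove these $m$ powers of $t$ one at a time.

**Lemma 3.1.** *There are tuples $u^0=\varphi,u^1,\dots,u^m\in k[t,x]^n$ and, for $0\le j<m$, polynomials $F_j\in k[y_1,\dots,y_n]$ and indices $i_j$ such that:*

1. *$F_j(\bar u^j)=0$ and $(\partial_{i_j}F_j)(\bar u^j)\ne0$ in $k[x]$;*
2. *$u^{j+1}$ is obtained from $u^j$ by replacing its $i_j$-th entry with $F_j(u^j)/t$.*

*Proof.* Suppose $u^0,\dots,u^j$ have been constructed and $j<m$. By the chain rule,
$$\mathrm{Jac}\,u^j=t^{m-j}\prod_{l<j}(\partial_{i_l}F_l)(u^l)\equiv0\pmod t. \tag{3.1}$$

We claim that the entries of $\bar u^j$ are algebraically dependent over $k$. In characteristic zero this follows from (3.1) and the Jacobian criterion. The following argument works in every characteristic.

Let $\mathcal O=k[t,x]_{(t)}$. For $l\le j$, let $A_l$ be the $k[t]$-algebra generated by the entries of $u^0,\dots,u^l$. Let $B_l$ be its localisation at the prime $A_l\cap t\,k[t,x]$. The ring $B_l$ is Noetherian, local and dominated by $\mathcal O$. Its fraction field is $k(t,x)$, because $\varphi$ is invertible over $K$.

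The module $\Omega_{B_l/k[t]}$ is generated by $du^l_1,\dots,du^l_n$. This is clear for $l=0$. For the inductive step, $B_{l+1}$ is a localisation of $B_l[\xi]$, where $t\xi=F_l(u^l)$. In the relation
$$t\,d\xi=\sum_i(\partial_iF_l)(u^l)\,du^l_i,$$
the coefficient of $du^l_{i_l}$ is a unit. So this generator can be eliminated.

Suppose the entries of $\bar u^j$ were algebraically independent. Every nonzero polynomial over $k$ in $u^j$ would then be a unit of $B_j$. Thus $y\mapsto u^j$ would make $B_j/tB_j$ a local $k(y)$-algebra, essentially of finite type, with zero module of differentials. Such an algebra is a field [EGA, 17.4.1].

The maximal ideal of $B_j$ would therefore be $tB_j$, making $B_j$ a discrete valuation ring. It is dominated by $\mathcal O$ and has the same fraction field, so $B_j=\mathcal O$. The $du^j_i$ would then generate $\Omega_{\mathcal O/k[t]}=\bigoplus_i\mathcal O\,dx_i$. This makes $\mathrm{Jac}\,u^j$ a unit of $\mathcal O$, contradicting (3.1). The claim follows.

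Choose a nonzero $F_j\in k[y]$ of least degree with $F_j(\bar u^j)=0$. Some partial derivative of $F_j$ is nonzero. Otherwise $k$ has characteristic $p>0$ and $F_j=H^p$, with $H$ defined over an algebraic closure of $k$. Expanding the coefficients of $H$ in a basis over $k$ would give a relation over $k$ of smaller degree.

Choose $i_j$ with $\partial_{i_j}F_j\ne0$. Minimality of the degree gives (1), and (2) then defines an element of $k[t,x]^n$. ∎

Put
$$J=\prod_{j<m}(\partial_{i_j}F_j)(\bar u^j)\ne0,$$
and fix $a\in k^n$ with $J(a)\ne0$. The steps of Lemma 3.1 need not be invertible. We now replace them, near $a$, by triangular steps.

Let $\mathfrak m$ be the maximal ideal of $k[[t,z_1,\dots,z_n]]$. A *formal step* is a tuple
$$\pi(y)=(y_1,\dots,y_{l-1},\ ty_l+H,\ y_{l+1},\dots,y_n),$$
where $H\in k[[t,y]]$ has zero constant term and does not involve $y_l$. Its Jacobian is $t$.

**Lemma 3.2.** *Let $c=\bar\varphi(a)$. There are $n$-tuples $v^0,\dots,v^m$ with entries in $\mathfrak m$, and formal steps $\pi_0,\dots,\pi_{m-1}$, such that*
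$$v^0=\varphi(a+z)-c,\qquad v^j=\pi_j(v^{j+1}),\qquad \mathrm{Jac}\,v^m=1 .$$

*Proof.* Along with $v^j$ we construct $\Theta_j\in k[[t,y]]^n$, with $\mathrm{Jac}\,\Theta_j$ a unit, such that
$$u^j(a+z)=\Theta_j(v^j).$$
Start with $\Theta_0=y+c$.

Given $v^j$ and $\Theta_j$ with $j<m$, put $P=F_j(\Theta_j)$. The constant term of $\Theta_j$ is $\bar u^j(a)$. At this point $F_j$ vanishes, while its gradient does not, since $J(a)\ne0$. So $P$ has zero constant term, and some $\partial P/\partial y_l$ is a unit. By the formal implicit function theorem,
$$P=W\cdot(y_l-H),$$
where $W$ is a unit, and $H$ has zero constant term and does not involve $y_l$.

The series $P(v^j)=F_j(u^j(a+z))$ is divisible by $t$. We can therefore write
$$v^j_l-H(v^j)=t\,(b+v^{j+1}_l)\qquad\text{with } b\in k,\ v^{j+1}_l\in\mathfrak m .$$
Put $v^{j+1}_i=v^j_i$ for $i\neq l$. Let $\pi_j$ be the formal step with $l$-th entry $ty_l+tb+H$. Then $v^j=\pi_j(v^{j+1})$.

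Define $\Theta_{j+1}$ by replacing the $i_j$-th entry of $\Theta_j\circ\pi_j$ with
$$t^{-1}P\circ\pi_j=(W\circ\pi_j)\,(y_l+b)\in k[[t,y]] .$$
Then $u^{j+1}(a+z)=\Theta_{j+1}(v^{j+1})$. By the chain rule,
$$\mathrm{Jac}\,\Theta_{j+1}=t^{-1}(\partial_{i_j}F_j)(\Theta_j\circ\pi_j)\cdot\big((\mathrm{Jac}\,\Theta_j)\circ\pi_j\big)\cdot t ,$$
which is a unit. This completes the induction.

Finally, $t^m=\mathrm{Jac}\,v^0=t^m\,\mathrm{Jac}\,v^m$. ∎

*Proof of Theorem C.* Substitute $z=t^Lx$ in $v^j$ and call the result $V^j$. Its entries lie in $t\,k[x][[t]]$. We have
$$V^0=t^df(x+t^{-L}a)-c .$$
Since $2L\ge L+1$, Taylor expansion in $z$ gives
$$V^m=b(t)+t^LAx+O(t^{L+1}),$$
with $b(t)\in k[t]^n$. Here $A\in\mathrm{SL}_n(k)$ is the Jacobian matrix of $v^m$ at $t=0$, $z=0$.

Put $M=m+L+1$. In each formal step $\pi_j$, replace the series $H$ by the sum $\tilde H$ of its terms of total degree less than $M$ in $(t,y)$. The result $\tilde\pi_j$ is a polynomial automorphism over $K$. Its inverse replaces $y_l$ with $(y_l-\tilde H)/t$.

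Define $\tilde V^0=V^0$ and $\tilde V^{j+1}=\tilde\pi_j^{-1}(\tilde V^j)$. Then
$$\tilde V^j=V^j+O(t^{M-j})\qquad(0\le j\le m).$$
Indeed, if this holds for $j$, then $\tilde H(\tilde V^j)=\tilde H(V^j)+O(t^{M-j})$. Also $\tilde H(V^j)=H(V^j)+O(t^M)$, because $V^j=O(t)$. Division by $t$ loses one order.

In particular $\tilde V^m=b(t)+t^LAx+O(t^{L+1})$. Set
$$\sigma(y)=t^{-L}A^{-1}\Big(\tilde\pi_{m-1}^{-1}\cdots\tilde\pi_0^{-1}(t^dy-c)-b(t)\Big).$$
Then $\sigma(f(x+t^{-L}a))=x+O(t)$. The Jacobian of $\sigma$ is $t^{-nL-m+nd}=1$, so $\sigma\in\mathcal E$ by (2.1). ∎

**Remark.** Together with Blanc's theorem, this already proves Theorem A in the Zariski ind-topology. Let $N\ne1$ be closed and normal, and let $f\in G$. Theorem C gives $\eta=\sigma fT_{a/t}\in\mathcal G_1$. Since $N$ contains the tame elements of $G$, we have $\eta_\lambda^{-1}f\in N$ for all $\lambda\ne0$. By (2.2), $f\in N$. The proof below does not use Blanc's theorem.

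## 4. Interpolation by automorphisms

For $\beta\in\mathcal G$, write $[\beta]=\beta\mathcal G_1$. The group $\mathcal G$ acts on these cosets on the left. Since $G$ normalises $\mathcal G_1$, there is a commuting right action $[\beta]g=[\beta g]$ of $G$. One may picture $[\beta]$ as the image under $\beta$ of the $t$-adic unit ball, with coordinates on it given modulo $t$.

Since $\beta^{-1}$ is a polynomial map over $K$, we have:

**(4.1)** For every $\beta\in\mathcal G$ there is $M$ such that $\beta'\in\mathcal G$ and $\beta'=\beta+O(t^M)$ imply $[\beta']=[\beta]$.

Call two tuples $u,v\in K[x]^r$ *separated* if, for independent sets of variables $x$ and $y$,
$$u(x)-v(y)=t^e(c+O(t))\qquad\text{for some } e\in\mathbb Z,\ c\in k^r\setminus\{0\}.$$
Call $\gamma\in\mathcal G$ *remote* if it is separated from the identity. Equivalently, $\gamma=t^e(c+O(t))$ with $e<0$ and $c\in k^n\setminus\{0\}$. Both notions are unchanged when the maps are multiplied on the right by elements of $\mathcal G_0$.

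**Lemma 4.1.** *Let $h\in\mathcal G$ and let $S,S'\subset\mathcal G$ be finite. There is a nonempty Zariski open set $U\subset k^n$ such that, for all large $L$ and all $a\in U$, each $hT_{a/t^L}\gamma$ with $\gamma\in S$ is separated from each element of $S'$.*

*Proof.* Let $d\ge1$ be the degree of $h$ in $x$. Write its homogeneous part of degree $d$ as $t^\nu(p+O(t))$, with $0\ne p\in k[x]^n$. For large $L$ we have $t^{Ld-\nu}h(t^{-L}y)=p(y)+O(t)$ and $t^L\gamma=O(t)$. Substituting $y=a+t^L\gamma$ gives
$$hT_{a/t^L}\gamma=t^{\nu-Ld}(p(a)+O(t)).$$
Take $U=\{p\ne0\}$, and note that $\nu-Ld\to-\infty$. ∎

**Lemma 4.2.** *Suppose $u\in K[x]$ is separated from each of $u_1,\dots,u_r\in K[x]$. For every $M\ge1$ there is $\chi\in K[Z]$ with $\chi(u)=1+O(t^M)$ and $\chi(u_j)=O(t^M)$ for all $j$.*

*Proof.* Subtracting the same element of $K$ from all the polynomials, we may assume $u(0)=0$. Separation then gives
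$$u_j=t^{e_j}(c_j+O(t)),\qquad u=O(t^{e_j+1}),$$
with $c_j\in k^*$. Number the $u_j$ so that $e_1\ge\dots\ge e_r$, and put $q_j=1-Z/(c_jt^{e_j})$. Then
$$q_j(u)=1+O(t),\qquad q_j(u_j)=O(t),\qquad q_l(u_j)=O(1)\ \text{ for } l>j .$$
Choose positive integers $N_1,\dots,N_r$ successively so that $\prod_{l\le j}q_l(u_j)^{N_l}=O(t)$ for each $j$. The product $q=\prod_l q_l^{N_l}$ satisfies $q(u)=1+O(t)$ and $q(u_j)=O(t)$. Take $\chi=1-(1-q^M)^M$. ∎

**Lemma 4.3.** *Let $S\subset\mathcal G$ be finite, $\beta\in\mathcal G$ and $\tau\in\mathcal E$. Suppose that $\beta$ and $\tau\beta$ are both separated from every element of $S$. Then some element of $\mathcal G$ sends $[\beta]$ to $[\tau\beta]$ and fixes $[\gamma]$ for all $\gamma\in S$.*

*Proof.* Write $\alpha\sim\alpha'$ if some element of $\mathcal G$ sends $[\alpha]$ to $[\alpha']$ and fixes all $[\gamma]$ with $\gamma\in S$. This is an equivalence relation.

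Call $\alpha$ *$l$-good* if its $l$-th entry is separated from the $l$-th entry of each $\gamma\in S$. Call it *good* if it is $l$-good for some $l$. The hypothesis involves finitely many nonzero leading vectors $c\in k^n$. Some $A\in\mathrm{SL}_n(k)$ makes all their first coordinates nonzero. Replacing $S,\beta,\tau$ by $AS,A\beta,A\tau A^{-1}$, we may assume that $\beta$ and $\tau\beta$ are good.

*Step 1. If $\alpha$ is $l$-good and $e$ is an elementary map changing a coordinate $x_i$ with $i\ne l$, then $\alpha\sim e\alpha$.*

Suppose $e$ adds $p$ to $x_i$. Apply Lemma 4.2 to the $l$-th entries, and let $h$ add $\chi(x_l)p$ to $x_i$. This map is again elementary. As $M$ grows, $h\alpha-e\alpha$ and all the $h\gamma-\gamma$ vanish to arbitrarily high order in $t$. Now use (4.1).

*Step 2. If $v\in K^n$ and both $\alpha$ and $T_v\alpha$ are good, then $\alpha\sim T_v\alpha$.*

Let $R_L$ be the translation by $(t^{-L},\dots,t^{-L})$, and suppose $\alpha$ is $l$-good. By Step 1 we may add $v_i+t^{-L}$ to the $i$-th entry of $\alpha$ for every $i\ne l$. For large $L$ the result is $i$-good for each $i\ne l$. So we may then add $v_l+t^{-L}$ to the $l$-th entry. Thus $\alpha\sim R_LT_v\alpha$ for all large $L$.

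The same argument, applied to $T_v\alpha$ and the zero vector, gives $T_v\alpha\sim R_LT_v\alpha$.

*Step 3. Conclusion.*

Every $\alpha\in\mathcal G$ has good translates, for example $R_L\alpha$ with $L$ large. By Step 2, they all lie in one equivalence class $\kappa(\alpha)$.

Let $e$ be elementary. For large $L$, both $R_L\alpha$ and $R_Le\alpha$ are $l$-good for every $l$. They differ by the elementary map $R_LeR_L^{-1}$. Step 1 gives $\kappa(e\alpha)=\kappa(\alpha)$. Hence $\kappa(\tau\beta)=\kappa(\beta)$, that is, $\tau\beta\sim\beta$. ∎

Theorem C allows us to pass from $\mathcal E$ to all of $\mathcal G$.

**Proposition 4.4.** *Let $S\subset\mathcal G$ be finite and $h\in\mathcal G$. Suppose that $\gamma$ and $h\gamma$ are remote for every $\gamma\in S$. Then for every $g\in G$ there is $h'\in\mathcal G$ with*
$$[h']=[g],\qquad [h'\gamma]=[h\gamma]\quad(\gamma\in S).$$

*Proof.* First let $g=\mathrm{id}$. Choose $L$ large and then $a$ general, and put $T=T_{a/t^L}$. By Lemma 4.1 and Theorem C, we can arrange that:

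- $T$ is separated from every element of $S$;
- $hT$ is separated from every element of $hS$;
- $[hT]=[\tau]$ for some $\tau\in\mathcal E$.

By Lemma 4.3, some $h_1$ sends $[\mathrm{id}]$ to $[T]$ and fixes each $[\gamma]$. Likewise, some $h_2$ sends $[\tau]$ to $[\mathrm{id}]$ and fixes each $[h\gamma]$. Take $h'=h_2hh_1$.

Now let $g$ be arbitrary. By Lemma 4.1, choose a translation $T$ such that all the $T\gamma$ and $gT\gamma$ are remote. Apply the first case to the pairs $(S,T)$ and $(gTS,\ hT^{-1}g^{-1})$. We obtain $h_1,h_2\in\mathcal G_1$ with
$$[h_1\gamma]=[T\gamma],\qquad [h_2gT\gamma]=[h\gamma]\quad(\gamma\in S).$$
Take $h'=h_2gh_1$. It lies in $\mathcal G_0$ and reduces to $g$. ∎

Call a finite family $(\alpha_i)$ in $\mathcal G$ *independent* if $\alpha_i^{-1}\alpha_j$ is remote whenever $i\ne j$.

**Proposition 4.5.** *Let $(\alpha_1,\dots,\alpha_r)$ and $(\beta_1,\dots,\beta_r)$ be independent families, and let $g_1,\dots,g_r\in G$. There is $h\in\mathcal G$ with $[h\alpha_i]=[\beta_ig_i]$ for all $i$.*

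*Proof.* We use induction on $r$, the case $r=0$ being trivial. Suppose $h_0$ works for all $i<r$. Put
$$S=\{\alpha_r^{-1}\alpha_i:i<r\},\qquad h_1=\beta_r^{-1}h_0\alpha_r .$$
The elements of $S$ are remote. So are those of $h_1S$, because $[h_1\alpha_r^{-1}\alpha_i]=[\beta_r^{-1}\beta_ig_i]$. Proposition 4.4, applied to $S$, $h_1$ and $g_r$, gives an element $h'$. Then $h=\beta_rh'\alpha_r^{-1}$ has the required properties. ∎

## 5. Word maps

We first construct independent families.

**Lemma 5.1.** *For every finite set $D\subset G\setminus\{\mathrm{id}\}$, there is $\rho\in G$ such that $\rho D\rho^{-1}$ contains no translation.*

*Proof.* The group $G$ is transitive on ordered tuples of distinct points of $k^n$ of any given length. To see this, change coordinates linearly so that the source points have distinct first coordinates and the target points have distinct second coordinates. Using Lagrange interpolation, add suitable polynomials in $x_1$ to $x_2,\dots,x_n$, and then add a polynomial in $x_2$ to $x_1$.

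The fixed locus of each $f\in D$ is a proper closed subset of $k^n$. So we can successively choose points $p_f,q_f$ such that all the points $p_f,f(p_f),q_f,f(q_f)$, for $f\in D$, are distinct. By transitivity, there is $\rho$ with
$$\rho(f(p_f))-\rho(p_f)\ne\rho(f(q_f))-\rho(q_f)$$
for all $f\in D$. Then no $\rho f\rho^{-1}$ is a translation. ∎

**Lemma 5.2.** *Let $C\subset G$ be finite, and suppose $c^{-1}c'$ is not a translation for distinct $c,c'\in C$. For general $a_1,\dots,a_m\in k^n$, put $T_i=T_{a_i/t}$. Then the family consisting of $T_0=\mathrm{id}$ and all $cT_i$, with $c\in C$ and $1\le i\le m$, is independent.*

*Proof.* Put $a_0=0$. Consider two members $cT_i$ and $c'T_j$ with $(c,i)\ne(c',j)$, and put $f=c^{-1}c'$. Then
$$(cT_i)^{-1}c'T_j=f(x+a_j/t)-a_i/t .$$
Let $d=\deg f$, and let $f^{\mathrm{top}}$ be the homogeneous part of $f$ of degree $d$. The expression above equals

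- $t^{-1}(-a_i+O(t))$ if $j=0$, in which case $i\geq1$;
- $t^{-d}(f^{\mathrm{top}}(a_j)+O(t))$ if $j\ge1$ and $d\ge2$;
- $t^{-1}(f^{\mathrm{top}}(a_j)-a_i+O(t))$ if $j\ge1$ and $d=1$.

Each leading vector is a nonzero polynomial function of $(a_1,\dots,a_m)$. In the last case with $i=j$, this holds because $f$ is not a translation. Choose the $a_i$ so that none of these vectors vanishes. ∎

### Proof of Theorem B: non-exceptional words

Write $w$ in reduced form:
$$w=c_sY_sc_{s-1}\cdots c_1Y_1c_0 .$$
Here $Y_i\in\{X_1^{\pm1},\dots,X_\ell^{\pm1}\}$ and $c_i\in G$, and $c_i\ne1$ whenever $Y_{i+1}=Y_i^{-1}$.

The set of exceptional words contains $G$ and is stable under multiplication by $G$ on either side. So $s\ge1$, and after changing $g$ we may assume $c_0=c_s=1$.

Let $r\ge0$ be the largest integer with $2r\le s$ such that
$$Y_{s+1-i}=Y_i^{-1}\quad(1\le i\le r),\qquad c_{s-i}=c_i^{-1}\quad(1\le i<r).$$
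Put $q=s-r$ and $u=Y_rc_{r-1}\cdots c_1Y_1$, with $u=1$ if $r=0$. If $q=r$, then $w=u^{-1}c_ru$ is exceptional. Hence $q>r$, and
$$w=u^{-1}w'u,\qquad w'=c_qY_qc_{q-1}\cdots Y_{r+1}c_r .$$
Moreover,
$$(Y_q^{-1},c_q^{-1})\neq(Y_{r+1},c_r). \tag{5.1}$$
This is clear if $q=r+1$. Otherwise it follows from the maximality of $r$.

Let $C=\{1,c_1,\dots,c_{q-1},c_q^{-1}\}$. We may conjugate $g$ and all the constants by one element of $G$. So by Lemma 5.1, we may assume that $C$ satisfies the hypothesis of Lemma 5.2. Take $T_0,\dots,T_{q-1}$ from that lemma and define
$$\alpha_i=c_{i-1}T_{i-1}\quad(1\le i\le q),\qquad \beta_i=T_i\quad(1\le i<q),\qquad \beta_q=c_q^{-1}T_r .$$
All of these belong to the independent family of Lemma 5.2. Put $g_i=1$ for $i<q$, and $g_q=g$. We shall assign values in $\mathcal G$ to the variables so that
$$Y_i[\alpha_i]=[\beta_ig_i],\quad\text{or equivalently}\quad Y_i^{-1}[\beta_i]=[\alpha_ig_i^{-1}]\qquad(1\le i\le q). \tag{5.2}$$

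Give $\alpha_i$ the label $Y_i$, and give $\beta_i$ the label $Y_i^{-1}$. We check that two entries of the list $\alpha_1,\beta_1,\dots,\alpha_q,\beta_q$ never have both the same label and the same value. Entries with the same value involve the same $T_j$. There are three cases.

- The entries $\beta_i$ and $\alpha_{i+1}$, with $i<q$. We would have $c_i=1$ and $Y_{i+1}=Y_i^{-1}$, contrary to reducedness.
- The entries $\alpha_{r+1}$ and $\beta_q$. This is excluded by (5.1).
- The entries $\beta_r$ and $\beta_q$, with $r\ge1$. We would have $c_q=1$ and $Y_q=Y_r=Y_{q+1}^{-1}$, contrary to reducedness.

Thus, for each variable $X$, the entries labelled $X$ form an independent family, and so do the entries labelled $X^{-1}$. The conditions that (5.2) imposes on $X$ match these two families exactly as in Proposition 4.5. Applying that proposition to each variable gives values $h_1,\dots,h_\ell\in\mathcal G$ satisfying (5.2).

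With these values, applying the letters one after another gives
$$u[\mathrm{id}]=[T_r],\qquad w'[T_r]=[T_r]g .$$
The left and right actions commute, so
$$w[\mathrm{id}]=u^{-1}[T_r]g=[g].$$
This says that $w(h_1,\dots,h_\ell)\in g\mathcal G_1$, which is the first assertion of the theorem. Every specialisation at $t=\lambda\in k^*$ lies in the image of the word map on $G$. By (2.2), that image is dense.

### Proof of Theorem B: exceptional words

The image of an exceptional word lies in a translate of one conjugacy class. Left multiplication is a homeomorphism, and the Euclidean ind-topology is finer than the Zariski one. So it suffices to show that no conjugacy class is dense in the Zariski ind-topology.

For $f\in G$, let $\nu(f)$ be the number of points $p$ over an algebraic closure of $k$ with $f(p)=p$ and $\det(Df(p)-I)\ne0$. Such fixed points are isolated, so $\nu(f)$ is finite. It is invariant under conjugation.

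Fix $r\ge1$ and $d\ge1$. Consider the scheme of tuples $(f,p_1,\dots,p_r)$, where $f$ is an endomorphism of degree at most $d$ and the $p_i$ are distinct fixed points of this kind. By the Jacobian criterion, it is étale over the affine space of such endomorphisms. Its image is therefore open. Hence $\{\nu\ge r\}$ is open in $G$.

This set is nonempty. Let $P\in k[Z]$ have $r$ simple roots, and put $\epsilon=(-1)^{n-1}$. The map
$$\big(x_2,\dots,x_n,\ \epsilon x_1+(1-\epsilon)x_2+P(x_2)\big)$$
belongs to $G$, and its fixed-point scheme is $\operatorname{Spec}k[Z]/(P)$.

The conjugacy class of $f$ therefore misses the nonempty open set $\{\nu\ge\nu(f)+1\}$. ∎

## 6. Consequences

**Corollary 6.1.** *In either topology, every nontrivial $w\in\mathbb F$ has dense image in $G$, and the product of any two nontrivial conjugacy classes of $G$ is dense.*

*Proof.* The projection $G*\mathbb F\to\mathbb F$ sends every exceptional word to $1$. Theorem B gives the first assertion.

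In the reduced form of a nonconstant exceptional word, the first and last variable letters are mutually inverse. So for $f_1,f_2\ne\mathrm{id}$, the reduced word $X_1f_1X_1^{-1}X_2f_2X_2^{-1}$ is not exceptional. Theorem B gives the second assertion. ∎

**Proof of Theorem A.** A nontrivial normal subgroup contains a nontrivial conjugacy class, and hence the product of that class with itself. By Corollary 6.1 the subgroup is dense. If it is closed, it equals $G$. ∎

**Corollary 6.2.** *In the Zariski ind-topology, the nontrivial closed normal subgroups of $\mathrm{Aut}_k(\mathbb A^n)$ are exactly the groups $\mathrm{Jac}^{-1}(H)$, where $H$ is $k^*$ or a finite subgroup of $k^*$.*

*Proof.* These groups are closed and normal. Conversely, let $N$ be closed and normal, and take $f\in N$ and $p\in k^n$ with $f(p)\ne p$. Some $g\in G$ fixes $p$ and moves $f(p)$. The commutator of $f$ and $g$ is then a nontrivial element of $N\cap G$. By Theorem A, $N\supset G$.

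Thus $N=\mathrm{Jac}^{-1}(H)$, where $H=\{\lambda\in k^*:(\lambda x_1,x_2,\dots,x_n)\in N\}$. This subgroup is Zariski closed in $k^*$, so it is finite or equal to $k^*$. ∎
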